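\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}

\title{Point Pattern Matching under Rigid Motions\\ in Truly Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
How quickly can we locate a pattern in a point set if the pattern may be turned as well as shifted? Given sets $P,Q\subseteq\R^d$ of at most $n$ points, the task is to list the rigid motions $g$ with $gP\subseteq Q$. For translations alone, near-linear algorithms are known. For rigid motions, the best known running times are $\tO(n^2)$ in the plane [Fischer; SODA~'25] and $O(n^{8/3+\eps})$ in space [Agarwal, Sharir; DCG~'02].

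We give the first truly subquadratic algorithms, running in time $\tO(n^{5/3})$ in the plane and $O(n^{1.99})$ in space. Both are Monte Carlo algorithms for arbitrary real inputs. In four dimensions the output can have quadratic size, so the problem is in truly subquadratic time exactly when $d\le3$. In the plane we can also allow $k$ mismatches in time $\tO(n^{5/3}+n^{4/3}k^{2/3})$, and we obtain almost-linear time for patterns of size $n^{1-o(1)}$.

The algorithms rest on a packing argument showing that large patterns have few occurrences. When there are still too many to check one at a time, the occurrences must have group structure. We exploit this structure through a sum-product estimate for the affine group and Prony's method, and in space also through fast matrix multiplication.
\end{abstract}

\section{Introduction}
Suppose we hold a chart of a constellation and want to find it in the sky. We know neither where to look nor which way up to hold the chart. This is exact \emph{Point Pattern Matching under rigid motions}: given a pattern $P\subseteq\R^d$ of $m$ points and a set $Q\subseteq\R^d$ of $n\ge m$ points, find the congruent copies of $P$ in $Q$. It is one of the basic problems of geometric pattern matching \cite{RL95,Box96,ATT98,Bra00,AS02}.

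If the orientation is known, only translations remain. This case, the \emph{Constellation} problem, is well understood. For integer points it has near-linear Monte Carlo \cite{CS98}, Las Vegas \cite{CH02} and deterministic \cite{Fis24} algorithms, and for real points it has a near-linear Las Vegas algorithm \cite{Fis25}.

For rigid motions there are two known approaches. The first lists all copies of an edge or a triangle of $P$ and checks each of the resulting candidate motions. Following the $O(mn^d)$-time algorithm of de Rezende and Lee \cite{RL95}, this led to time $\tO(mn^{4/3})$ in the plane \cite{ATT98} and $O(mn^{5/3+\eps})$ in space \cite{Box96,ATT98,Bra00,AS02}. In the plane, the number of candidates can also be bounded by counting equal distances \cite{ATT98}. With the theorem of Guth and Katz \cite{GK15} this gives time $\tO(m^{1/2}n^{3/2})$. The second approach guesses enough points to make the remaining motions commute and then solves a Constellation instance. It takes time $\tO(n^d)$, for approximate matching \cite{CS98,Fis24} as well as for exact matching \cite{Fis25}.

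In the worst case the best bounds are therefore about $n^2$ in the plane and $n^{8/3}$ in space. Both approaches meet the same obstacle. A pattern of $\Omega(n)$ points can occur $\Omega(n)$ times, so the candidates cannot be checked separately. Convolutions check many candidates at once, but they need a commutative group. This raises the question:
\begin{center}
\emph{Is Point Pattern Matching under rigid motions in truly subquadratic time?}
\end{center}

\subsection{Our Core Results}
We show that the answer is yes, both in the plane and in space. All our algorithms run on the real RAM, are randomized, and succeed with high probability.

\begin{theorem}[Rigid Motions in the Plane]\label{thm:plane}
Given $P,Q\subseteq\R^2$ with $2\le|P|\le|Q|=n$, we can list all rigid motions $g$ with $gP\subseteq Q$ in time $\tO(n^{5/3})$.
\end{theorem}

\begin{theorem}[Rigid Motions in Space]\label{thm:space}
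Given $P,Q\subseteq\R^3$ with $|P|\le|Q|=n$, where $P$ is not collinear, we can list all rigid motions $g$ with $gP\subseteq Q$ in time $O(n^{1.99})$.
\end{theorem}

The conditions on $P$ only make the output finite. For a collinear pattern in space we list its congruent copies in the same time. We assume nothing about general position, spread or bit length.\footnote{In the plane, integer coordinates bounded by $M$ allow only $M^{o(1)}$ rotation angles, by the divisor bound. The difficulty there lies in real or very long coordinates. This shortcut is not available in space.}

These theorems cover all dimensions above one in which subquadratic listing is possible. In $\R^4$, let $P=\{\pm e_1,\dots,\pm e_4\}$, and let $Q$ consist of two regular $(n/2)$-gons on the unit circles of the $e_1e_2$-plane and the $e_3e_4$-plane, where $8\mid n$. This classical construction of Lenz has $\Omega(n^2)$ occurrences.

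\paragraph{With \boldmath$k$ Mismatches}
The planar algorithm tolerates up to $\sqrt n$ missing points at no extra cost. It stays truly subquadratic for $k\le n^{1-\Omega(1)}$ missing points.

\begin{theorem}[Rigid Motions with Mismatches]\label{thm:mismatches}
Fix $\gamma>0$. Given $P,Q\subseteq\R^2$ of sizes $m\le n$ and $0\le k\le\min\{(1-\gamma)m,\,m-2\}$, we can list all rigid motions $g$ with $|gP\setminus Q|\le k$ in time $\tO(n^{5/3}+n^{4/3}k^{2/3})$.
\end{theorem}

\paragraph{Dense Patterns}
Earlier algorithms are slowest when $P$ is almost as large as $Q$. For such patterns we obtain the optimal exponent.

\begin{theorem}[Dense Patterns]\label{thm:dense}
For every $\eps>0$ there is a $\delta>0$ such that, given $P,Q\subseteq\R^2$ with $n^{1-\delta}\le|P|\le|Q|=n$, we can list all rigid motions $g$ with $gP\subseteq Q$ in time $O(n^{1+\eps})$.
\end{theorem}

Some restriction on $P$ is necessary here, since a two-point pattern can have $n^{1+\Omega(1)}$ occurrences \cite{OAI26,Saw26}.

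\subsection{Technical Highlights}
The planar algorithm has three ingredients.

\paragraph{Step 1: Large Patterns Have Few Occurrences}
Around each point of $P$, draw the ball that reaches its nearest neighbor. These balls have bounded overlap, a standard fact (see e.g.\ \cite{MTTV97}). In any occurrence of $P$, a typical ball therefore contains only $O(n/m)$ points of $Q$. This lets us apply incidence bounds to small \emph{windows} of $Q$. In the plane, the number of candidates drops from $n^{4/3}$ to $n^{4/3}/m^{1/3}$. For $m\le\sqrt n$ we can check them all in time $\tO(n^{5/3})$.

\paragraph{Step 2: Checking a Fan at Once}
A \emph{fan} is the set of all planar motions with a given rotation angle, or of all motions that send a given point to a given point. Fans are cosets of commutative subgroups. We check a set $A$ of candidates from one fan in time near-linear in the size of its \emph{footprint} $\bigcup_{g\in A}gP$. This is a version, for real inputs and for both kinds of fans, of Fischer's algorithm for Partial Convolution \cite{Fis24}. As in his algorithm for real sumsets \cite{Fis25}, we use Prony's method.

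\paragraph{Step 3: Few Fans Suffice}
For $m\gg\sqrt n$, any large family of copies of $P$ in $Q$ must overlap heavily. If $gP$ and $hP$ overlap, then $g^{-1}h$ is a partial symmetry of $P$. Partial symmetries are scarce, by the work of Elekes and Sharir \cite{ES11} and Guth and Katz \cite{GK15}, so many of the quotients $g^{-1}h$ coincide. A sum-product estimate of Petridis, Roche-Newton, Rudnev and Warren \cite{PRRW22} says that this forces the motions to concentrate on fans. The same phenomenon is known for rich lines in grids, from work of Elekes \cite{Ele97} and Murphy \cite{Mur21}. We turn it into an efficiently computable partition of the candidates with total footprint $\tO(n^{5/3})$.

\paragraph{From the Plane to Space}
In space, a collinear part of $P$ does not determine a motion. We therefore cut $P$ into $L$ collinear pieces, each lying in a ball that also contains a proper triangle of $P$. If $L$ is polynomially smaller than $n$, the pieces have few distinct placements, and we check them by Step~2. Otherwise the candidates have few distinct quotients $gh^{-1}$. We then write every candidate as a product of two motions from two short lists, in baby-step giant-step fashion, and check all of them with one matrix product.

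\subsection{Open Questions}
\begin{enumerate}
\item \emph{Is the planar problem in time $\tO(n^{4/3})$?} This is the best known bound even for two-point patterns. We do not claim that either of the exponents $5/3$ and $1.99$ is optimal.
\item \emph{Can the algorithms be derandomized?}
\item \emph{In $\R^4$, can one decide whether an occurrence exists in truly subquadratic time?}
\end{enumerate}

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and states the results we use. Section~\ref{sec:windows} contains the packing argument, and Section~\ref{sec:fans} shows how to check fans. We prove Theorems~\ref{thm:plane}, \ref{thm:mismatches} and~\ref{thm:dense} in Section~\ref{sec:plane}, and Theorem~\ref{thm:space} in Section~\ref{sec:space}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $m=|P|\le|Q|=n$ and $d\in\{2,3\}$. Both $\tO(\cdot)$ and $\lesssim$ hide factors polylogarithmic in $n$. ``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$. Balls are closed.

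A \emph{motion} is an orientation-preserving isometry. To include reflections, we run each algorithm a second time on a mirror image of $P$. A motion is determined by the images of two distinct points if $d=2$, and of three non-collinear points if $d=3$. A point $p\in P$ is \emph{matched} by $g$ if $g(p)\in Q$, and is a \emph{mismatch} otherwise.

\begin{problem}[Point Pattern Matching under Rigid Motions]
Given $P,Q\subseteq\R^d$ and $k\ge0$, list all motions with at most $k$ mismatches. We call these motions \emph{occurrences}. Unless stated otherwise, $k=0$.
\end{problem}

\paragraph{Filtering}
After sorting $Q$, we can test in time $O(\log n)$ whether a point is matched. By Chernoff's bound, $O((m/D)\log n)$ random points of $P$ distinguish, with high probability, a motion with at most $D$ mismatches from one with more than $2D$ (for $1\le D\le m$). Likewise, $O(\log n)$ random points estimate the matched fraction up to any constant additive error. We call discarding motions by these tests \emph{filtering}.

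\paragraph{Fans}
We identify $\R^2$ with $\C$, so that planar motions are the maps $g(z)=az+b$ with $|a|=1$. A \emph{translation fan} consists of all motions with a given value of $a$. A \emph{rotation fan} consists of all motions with $g(c)=o$, for given $c,o\in\C$. In the coordinates $(a,b)$, these fans lie on the vertical lines and on the lines $b=o-ca$, respectively. Thus any two distinct motions lie in exactly one fan. If $F$ is a fan and $g$ is a motion, then $gF$ is a fan. The \emph{footprint} of a set $A$ of motions is $AP=\bigcup_{g\in A}gP$.

\paragraph{Incidence Bounds}
We use the following known results.

\begin{theorem}[Incidence Bounds]\label{thm:incidence}
Let $Y$ be a set of $s$ points and let $\eps>0$ be a constant.
\begin{enumerate}
\item[(a)] If $Y\subseteq\R^2$, then $O(s^{4/3})$ pairs in $Y$ have any given positive distance \cite{SST84}. They can be listed in time $\tO(s^{4/3})$ (see \cite{KS97,ATT98}).
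\item[(b)] If $Y\subseteq\R^3$, then $O(s^{5/3+\eps})$ triples in $Y$ are congruent to any given non-collinear triple \cite{AS02}. They can be listed in time $O(s^{7/4+\eps})$ \cite{Bra00}.
\item[(c)] If $Y\subseteq\R^3$ and $j\ge2$, then $O(s^2/j^3+s/j)$ lines contain at least $j$ points of $Y$. These lines have $O(s^2/j^2+s)$ incidences with $Y$ (by \cite{ST83} and a generic projection).
\item[(d)] If $Y\subseteq\R^2$, then $O(s^3\log s)$ quadruples in $Y$ satisfy $|y_1-y_2|=|y_3-y_4|\neq0$ \cite{GK15}.
\end{enumerate}
\end{theorem}

The \emph{energy} $E(A)$ of a finite set $A$ of motions is the number of solutions to $g_1^{-1}h_1=g_2^{-1}h_2$ with $g_1,h_1,g_2,h_2\in A$. The next bound holds for all finite sets of invertible affine maps of $\C$. We only need it for motions.

\begin{theorem}[Energy Bound \cite{PRRW22}]\label{thm:energy}
Let $A$ be a finite set of planar motions with at most $\tau$ elements in each translation fan and at most $\mu$ elements in each rotation fan. Then $E(A)=O(\tau^{1/2}|A|^{5/2}+\mu|A|^2)$.
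\end{theorem}

\paragraph{Machine Model}
We use the standard real RAM with random bits and without a floor function. In this model the following operations on polynomials over $\C$ take near-linear time \cite{GG13}: multiplication, division, Taylor shift, extended gcd, multipoint evaluation, reduction modulo many polynomials, and recovering the minimal polynomial of a linear recurrence of order at most $t$ from $2t$ terms. The $j$ nearest neighbors of every point in an $s$-point set can be found in total time $\tO(js)$ \cite{CK95}. Two $t\times t$ matrices can be multiplied in time $O(t^{2.38})$ \cite{CW90}.

\section{Large Patterns Have Few Occurrences}\label{sec:windows}
Call a finite family of balls of positive radii \emph{separated} if no ball contains the center of another one in its interior. Motions preserve this property. The next lemma collects standard facts from the proof of the Besicovitch covering theorem.

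\begin{lemma}[Separated Families]\label{lem:separated}\leavevmode
\begin{enumerate}
\item[(a)] Every point lies in $O(1)$ balls of a separated family.
\item[(b)] Every ball of radius $\rho$ meets $O(1)$ balls of radius at least $\rho$ in a separated family.
\item[(c)] Suppose that each point of a finite set $Y$ is the center of a given ball of positive radius. Scan the balls by decreasing radius, and keep a ball unless its center is interior to a ball kept earlier. The kept balls are separated, and their interiors cover $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $z$ lie in two balls with centers $c,c'\ne z$. Then $|c-c'|$ is at least both radii, and hence at least $|c-z|$ and $|c'-z|$. So $c$ and $c'$ span an angle of at least $60^\circ$ at $z$. Only $O(1)$ directions can be pairwise this far apart.

(b) Let $B$ be the given ball. Each ball in question contains a ball of radius $\rho$ that meets $B$. These smaller balls all lie within distance $3\rho$ of the center of $B$. Now apply (a) and compare volumes.

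(c) A point of $Y$ is either a kept center or interior to a kept ball. The distance between two kept centers is at least the radius of the earlier ball, which is the larger of the two radii.
\end{proof}

The following lemma is used only in the analysis. Its point is that the windows do not depend on the family of balls, so the same windows serve all occurrences.

\begin{lemma}[Windows]\label{lem:windows}
Let $x\ge1$. For every $\rho>0$ there is a collection $\cW_\rho$ of subsets of $Q$, called \emph{windows}, such that:
\begin{enumerate}
\item[(a)] Each window has $O(x)$ points, and $\sum_{W\in\cW_\rho}|W|=O(n)$.
\item[(b)] Call a ball $B$ of radius $\rho$ \emph{light} if $B\cap Q$ is contained in a window of $\cW_\rho$, and \emph{heavy} otherwise. Every separated family has $O(n/x)$ heavy balls.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x\ge n$, take $Q$ as the only window. Otherwise, around each $q\in Q$ take the smallest ball with more than $x$ points of $Q$. Its interior has at most $x$ points. Let $\cD$ be the separated subfamily given by Lemma~\ref{lem:separated}(c). By Lemma~\ref{lem:separated}(a) we have $|\cD|=O(n/x)$.

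Let $Q_\rho$ be the set of points of $Q$ that are interior to a ball of $\cD$ of radius at least $\rho$. By Lemma~\ref{lem:separated}(b), any ball of radius $\rho$ contains $O(x)$ points of $Q_\rho$. Let $\cW_\rho$ consist of the intersections of $Q_\rho$ with the axis-parallel cubes of side $4\rho$ whose corners lie in $2\rho\Z^d$. Each cube is covered by $O(1)$ balls of radius $\rho$, and each point lies in $O(1)$ cubes. This gives (a).

Every ball of radius $\rho$ lies in one of the cubes. If it is heavy, it therefore contains a point of $Q\setminus Q_\rho$, and so it meets a smaller ball of $\cD$. By Lemma~\ref{lem:separated}(b), each ball of $\cD$ meets $O(1)$ larger balls of any separated family. This gives (b).
\end{proof}

\begin{lemma}[Few Candidates in the Plane]\label{lem:few}
Fix $\gamma>0$ and let $P,Q\subseteq\R^2$. Only $O(n^{4/3}/m^{1/3})$ motions match at least $\max\{2,\gamma m\}$ points of $P$.
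\end{lemma}
\begin{proof}
For distinct $p,p'\in P$, let $B(p,p')$ be the ball with center $p$ and radius $|p-p'|$. Let $C$ be a large constant depending on $\gamma$. Call the ordered pair $(p,p')$ \emph{short} if $B(p,p')$ contains at most $C$ points of $P$. There are at most $Cm$ short pairs. Apply Lemma~\ref{lem:windows} with $x=Cn/m$.

Consider a motion $g$ as in the statement, and let $P_g$ be its set of matched points. For $p\in P_g$, let $p^*$ be a nearest other point of $P_g$. The balls $B(p,p^*)$ are separated. By Lemma~\ref{lem:separated}(a), only $O(m/C)$ of the pairs $(p,p^*)$ are not short. By Lemma~\ref{lem:windows}(b), only $O(m/C)$ of the balls $gB(p,p^*)$ are heavy. For large $C$, there remain at least $\gamma m/2$ short pairs $(p,p')$ such that $g(p)$ and $g(p')$ lie in a common window of $\cW_{|p-p'|}$.

Now fix a short pair $(p,p')$. A motion is determined by the images of $p$ and $p'$. By Theorem~\ref{thm:incidence}(a), the number of motions that map both into a common window of $\cW_{|p-p'|}$ is $\sum_W O(|W|^{4/3})=O(nx^{1/3})$. Double counting bounds the number of motions $g$ by
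\[
\frac{Cm}{\gamma m/2}\cdot O(nx^{1/3})=O(n^{4/3}/m^{1/3}).\qedhere
\]
\end{proof}

\section{Checking Fans via Prony's Method}\label{sec:fans}
In this section we count the matched points for many motions at once. We never list the footprint, but work with the polynomial that vanishes on it.

\begin{lemma}[Checking Fans]\label{lem:fans}
Let $Q\subseteq\C$. For $i=1,\dots,r$, let $P_i\subseteq\C$ be nonempty, and let $A_i$ be a nonempty set of motions from a given fan, where $r$ and all set sizes are polynomial in $n$. With high probability we can compute $|gP_i\cap Q|$ for all $i$ and all $g\in A_i$ in total time
\[
\tO\Bigl(n+\sum_i\bigl(|A_i|+|A_iP_i|\bigr)\Bigr).
\]
\end{lemma}
\begin{proof}
Consider one pair $(A,P)=(A_i,P_i)$, and note that $|P|\le|AP|$. For $g(z)=az+b$ in $A$ and $p\in P$ we can write
\begin{align*}
g(p)&=w_g+v_p &&\text{in a translation fan, with } w_g=b,\ v_p=ap,\\
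g(p)&=o+w_gv_p &&\text{in a rotation fan, with } w_g=a,\ v_p=p-c.
\end{align*}

\begin{claim}\label{clm:primitives}
For $t\ge1$, each of the following takes time $\tO(t+|A|+|P|)$:
\begin{enumerate}
\item[(a)] Compute the moments $s_j=\sum_{g\in A}\sum_{p\in P}g(p)^j$ for $0\le j<2t$.
\item[(b)] Given a polynomial $f$ of degree at most $t$ and weights $\beta_p$, compute $\sum_{p\in P}\beta_pf(g(p))$ for all $g\in A$.
\end{enumerate}
\end{claim}
\begin{proof}
The power sums $\sigma_j=\sum_p\beta_pv_p^j$ are the coefficients of the series $\sum_p\beta_p/(1-v_pX)$. We obtain the first $2t$ of them by adding these fractions along a binary tree and dividing. In the same way we compute $\pi_j=\sum_gw_g^j$.

For (a), use unit weights. In a translation fan we have $\sum_js_jX^j/j!=(\sum_j\pi_jX^j/j!)(\sum_j\sigma_jX^j/j!)$. In a rotation fan we have $\sum_js_jX^j/j!=(\sum_jo^jX^j/j!)(\sum_j\pi_j\sigma_jX^j/j!)$. Either way one multiplication suffices.

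For (b), the desired sum is the value at $w_g$ of a polynomial $R$ that does not depend on $g$. In a translation fan, writing $f=\sum_jf_jX^j$, it is
\[
R(X)=\sum_\ell\frac{X^\ell}{\ell!}\sum_j(\ell+j)!\,f_{\ell+j}\,\frac{\sigma_j}{j!},
\]
and its coefficients are given by one convolution. In a rotation fan, writing $f(o+X)=\sum_jf_jX^j$, it is $R(X)=\sum_jf_j\sigma_jX^j$. We finish by multipoint evaluation.
\end{proof}

Part (b) is essentially the transpose of part (a). It plays the role that the Baur-Strassen theorem \cite{BS83} plays in \cite{Fis24}.

\begin{claim}\label{clm:prony}
With high probability we can compute $\Lambda=\prod_{z\in AP}(X-z)$ in time $\tO(|A|+|AP|)$.
\end{claim}
\begin{proof}
We have $s_j=\sum_{z\in AP}c_zz^j$ with positive integers $c_z$. Hence the sequence $(s_j)$ is linearly recurrent with minimal polynomial $\Lambda$. For $t=1,2,4,\dots$, we run the recurrence solver on $s_0,\dots,s_{2t-1}$. If it returns a monic polynomial $f$ of degree at most $t$, we apply Claim~\ref{clm:primitives}(b) with independent random integer weights from a polynomially large range. We accept $f$ if all sums are zero.

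If $t\ge|AP|$, then $f=\Lambda$ and we accept. If $t<|AP|$, then $f$ does not vanish on all of $AP$. One of the sums is then a nonzero linear form in the weights, and we reject with high probability.
\end{proof}

Compute the polynomials $\Lambda_i$ for all $i$. Compute $H=\prod_{q\in Q}(X-q)$ once, and reduce it modulo all $\Lambda_i$ simultaneously, in time $\tO(n+\sum_i\deg\Lambda_i)$. From the remainders we obtain $\Gamma_i=\gcd(H,\Lambda_i)$, whose roots are the points of $A_iP_i\cap Q$. Since $\Lambda_i$ is squarefree, the extended Euclidean algorithm gives a polynomial $f_i$ of degree less than $\deg\Lambda_i$ with
\[
f_i\equiv1\pmod{\Gamma_i},\qquad f_i\equiv0\pmod{\Lambda_i/\Gamma_i}.
\]
On the footprint $A_iP_i$, the polynomial $f_i$ is the indicator function of $Q$. So Claim~\ref{clm:primitives}(b), applied to $f_i$ with unit weights, returns $|gP_i\cap Q|$ for all $g\in A_i$.
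\end{proof}

\section{From Rigid Motions to Fans}\label{sec:plane}
We now turn to the planar algorithms. We first show that many occurrences of a large pattern force a rich fan.

\begin{lemma}[Occurrences Concentrate on Fans]\label{lem:concentrate}
Let $m^2\ge8n$. Let $A$ be a finite set of motions, each matching at least $m/2$ points, with at most $\tau$ elements in each translation fan and at most $\mu$ in each rotation fan. Then
\[
|A|\lesssim(n^2/m)^{2/3}\tau^{1/3}+(n^2/m)^{1/2}\mu^{1/2}.
\]
\end{lemma}
\begin{proof}
For a motion $v$, let $\kappa(v)=|P\cap vP|$, and let $r(v)$ be the number of pairs $(g,h)\in A^2$ with $g^{-1}h=v$. By Cauchy-Schwarz,
\[
\sum_vr(v)\kappa(v)=\sum_{g,h\in A}|gP\cap hP|\ge\sum_{q\in Q}|\{g\in A:q\in gP\}|^2\ge\frac{|A|^2m^2}{4n}.
\]
The terms with $\kappa(v)\le1$ contribute at most $|A|^2$, which is at most half of the right-hand side. The sum $\sum_v\kappa(v)(\kappa(v)-1)$ over all motions counts the quadruples of Theorem~\ref{thm:incidence}(d) in $P$. Hence $\sum_{\kappa(v)\ge2}\kappa(v)^2\lesssim m^3$. Since $\sum_vr(v)^2=E(A)$, a second application of Cauchy-Schwarz gives
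\[
\Bigl(\frac{|A|^2m^2}{8n}\Bigr)^2\lesssim E(A)\cdot m^3.
\]
By Theorem~\ref{thm:energy} we get $|A|^4\lesssim(n^2/m)(\tau^{1/2}|A|^{5/2}+\mu|A|^2)$, and the lemma follows.
\end{proof}

\subsection{The Planar Algorithm}
Theorem~\ref{thm:plane} is the case $k=0$ of Theorem~\ref{thm:mismatches}.

\begin{proof}[Proof of Theorem~\ref{thm:mismatches}]
The algorithm has four steps.
\begin{enumerate}
\item \emph{Candidates.} Pick $O(\log n)$ random pairs of distinct points of $P$. For each pair, list all motions that map it into $Q$, using Theorem~\ref{thm:incidence}(a). Filter these motions, keeping all that match at least $\gamma m$ points and none that match fewer than $\gamma m/2$. Let $S$ be the resulting set. By Lemma~\ref{lem:few}, $|S|\le N$ for some $N=\Theta(n^{4/3}/m^{1/3})$.

\item \emph{Small patterns.} If $m^2<8n$ or $m<16$ or $k>m/4$, check every motion in $S$ directly and stop. Otherwise filter $S$ with threshold $D=\max\{k,\sqrt m\}$. Afterwards every motion in $S$ has at most $2D\le m/2$ mismatches.

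\item \emph{Rotation blocks.} Let $\mu=\lceil n^{4/3}/m\rceil$. Repeat the following $\Theta((N/\mu)\log n)$ times, or until $S$ is empty. Pick a random $g\in S$, and group the other motions in $S$ by the fan they share with $g$. Whenever a group lies in a rotation fan and has at least $\mu$ elements, remove it from $S$ and call it a \emph{rotation block}.

\item \emph{Translation blocks.} Partition the remaining motions by their translation fans, and call the parts \emph{translation blocks}. Apply Lemma~\ref{lem:fans} to all blocks of both kinds, and report the motions with at most $k$ mismatches.
\end{enumerate}

\begin{claim}[Correctness]
With high probability the algorithm reports exactly the occurrences.
\end{claim}
\begin{proof}
An occurrence matches at least $\max\{2,\gamma m\}$ points, so it matches a random pair with probability at least $\gamma^2/2$. There are only polynomially many occurrences. With high probability all of them become candidates and survive both filters. For every surviving motion we then count the mismatches exactly.
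\end{proof}

\begin{claim}[Total Footprint]\label{clm:footprint}
With high probability, the footprints of all blocks have total size $\tO(n^{5/3}+ND)$.
\end{claim}
\begin{proof}
A block $A$ has $|AP\cap Q|\le\min\{n,m|A|\}$ and $|AP\setminus Q|\le2D|A|$. The points outside $Q$ thus contribute at most $2ND$ in total, and it remains to count the points inside $Q$.

There are at most $N/\mu=O(m^{2/3})$ rotation blocks. They contribute $O(nm^{2/3})=O(n^{5/3})$.

For the translation blocks, we first show that after Step~3 no rotation fan contains more than $\mu$ motions of $S$. Fix one of the at most $N^2$ rotation fans that contain two candidates. As long as it has more than $\mu$ remaining motions, each iteration picks one of them with probability at least $\mu/N$, and then removes all the others. The assertion follows by a union bound.

Let $\tau=\lceil n/m\rceil$. From each translation block $A$ select $\min\{|A|,\tau\}$ motions, and let $A^*$ be the set of all selected motions. Since $\min\{n,m|A|\}\le m\min\{|A|,\tau\}$, the translation blocks contribute at most $m|A^*|$. By Lemma~\ref{lem:concentrate},
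\[
|A^*|\lesssim\Bigl(\frac{n^2}m\Bigr)^{2/3}\Bigl(\frac nm\Bigr)^{1/3}+\Bigl(\frac{n^2}m\Bigr)^{1/2}\Bigl(\frac{n^{4/3}}m\Bigr)^{1/2}=\frac{2n^{5/3}}m.\qedhere
\]
\end{proof}

\begin{claim}[Running Time]
With high probability the algorithm takes time $\tO(n^{5/3}+n^{4/3}k^{2/3})$.
\end{claim}
\begin{proof}
Step~1 takes time $\tO(n^{4/3})$. The direct check in Step~2 takes time $\tO(Nm)=\tO(n^{4/3}m^{2/3})$, and is used only if $m=O(\sqrt n+k)$. The filter takes time $\tO(N\sqrt m)=\tO(n^{3/2})$. Each iteration of Step~3 amounts to sorting, so this step takes time $\tO(N^2/\mu)=\tO(n^{4/3}m^{1/3})$. By Lemma~\ref{lem:fans} and Claim~\ref{clm:footprint}, Step~4 takes time $\tO(n^{5/3}+ND)$. Finally, $ND=O(n^{3/2}+n^{4/3}k^{2/3})$ because $k\le m\le n$.
\end{proof}

\noindent These claims prove the theorem.
\end{proof}

\subsection{Dense Patterns}
For dense patterns we can iterate the step from motions to their quotients. The following statement is a form of Murphy's theorem on rich lines in grids \cite{Mur21}. We include a short derivation from Theorem~\ref{thm:energy}, which follows his iteration.

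\begin{lemma}[A Very Rich Fan]\label{lem:murphy}
For every $\eps>0$ there is a $\delta>0$ such that the following holds for large $n$. Let $Y\subseteq\C$ with $|Y|\le2n$, and let $A$ be a nonempty set of motions $g$ with $|gY\cap Y|\ge n^{1-\delta}/2$. Then some fan contains at least $n^{-\eps}|A|$ elements of $A$.
\end{lemma}
\begin{proof}
Call $g$ \emph{$\alpha$-rich} if $|gY\cap Y|\ge\alpha|Y|$. Let $J=\lceil16/\eps\rceil$, $\alpha_0=n^{-\delta}/4$ and $\alpha_{j+1}=\alpha_j^2/2$. For small $\delta$ we have $\alpha_J|Y|\ge2$, so at most $|Y|^4$ motions are $\alpha_J$-rich.

Starting from $A_0=A$, we construct nonempty sets $A_j$ of $\alpha_j$-rich motions for $j\le J$. By Cauchy-Schwarz, $\sum_{g,h\in A_j}|gY\cap hY|\ge\alpha_j^2|Y||A_j|^2$. So the quotient $g^{-1}h$ is $\alpha_{j+1}$-rich for at least $\alpha_{j+1}|A_j|^2$ pairs. Split these quotients into $O(\log n)$ dyadic classes by their number of representations. This yields a class $A_{j+1}$ and a number $r_j$ such that every element of $A_{j+1}$ has at least $r_j$ representations, and
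\[
r_j|A_{j+1}|\ge\eta|A_j|^2,\qquad\text{where }\eta=\Theta(\alpha_J/\log n).
\]

Let $\phi_j$ be the largest fraction of $A_j$ that lies in one fan. If the fan $F$ attains $\phi_{j+1}$, then at least $\phi_{j+1}\eta|A_j|^2$ pairs from $A_j$ have $g^{-1}h\in F$. For some $g$, the fan $gF$ therefore contains at least $\phi_{j+1}\eta|A_j|$ elements of $A_j$. Thus $\phi_j\ge\eta\phi_{j+1}$.

Since $1\le|A_j|\le(2n)^4$ for all $j$, some $j<J$ has $|A_{j+1}|\le(2n)^{4/J}|A_j|$. For this $j$,
\[
E(A_j)\ge r_j^2|A_{j+1}|\ge\eta^2(2n)^{-4/J}|A_j|^3.
\]
Theorem~\ref{thm:energy} gives $E(A_j)=O(\phi_j^{1/2}|A_j|^3)$. Hence $\phi_j=\Omega(\eta^4n^{-\eps/2})$ and $\phi_0=\Omega(\eta^{J+4}n^{-\eps/2})$. This exceeds $n^{-\eps}$ if $\delta$ is small enough and $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Take $\delta\le\eps$ as in Lemma~\ref{lem:murphy}. We give an algorithm in time $\tO(n^{1+3\eps})$, which suffices after rescaling $\eps$.

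\emph{Candidates.} For $p\in P$, let $p^*$ be a nearest other point of $P$. The balls with center $p$ and radius $|p-p^*|$ are separated. By Lemma~\ref{lem:separated}(a), any occurrence $g$ maps at least half of them to balls with at most $x=O(n/m)$ points of $Q$. For such $p$, the point $g(p^*)$ is among the $x$ nearest neighbors of $g(p)$ in $Q$. We pick $O(\log n)$ random points $p$ and try all $nx$ such images of $(p,p^*)$. After filtering, we have a set $S$ of $\tO(n^{1+\delta})$ motions that contains all occurrences with high probability. Each of them matches at least $m/2$ points.

\emph{Blocks.} Lemma~\ref{lem:murphy}, with $Y=P\cup Q$, applies to every nonempty subset of $S$. To find a fan with an $n^{-\eps}$ fraction of the remaining motions, we pick $O(n^\eps\log n)$ random remaining motions $g$ and group the others by the fan they share with $g$. We remove the motions in the richest fan found, and repeat. This partitions $S$ into $\tO(n^\eps)$ blocks, each within a fan, in time $\tO(n^{2\eps}|S|)$.

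\emph{Checking.} We add the pattern gradually, in the spirit of the scaling arguments in \cite{Fis24,Fis25}. Order $P$ randomly, and let $P_i$ consist of its first $\min\{2^i,m\}$ points. For $i=0,\dots,\lceil\log_2m\rceil$, apply Lemma~\ref{lem:fans} to all blocks with the pattern $P_i$, and discard the motions with a mismatch. Given $P_i$, the set $P_{i-1}$ is a random subset of at least half its size. A motion with $\ell$ mismatches in $P_i$ therefore survives round $i-1$ with probability at most $2^{-\ell}$. With high probability, every motion entering round $i$ has $O(\log n)$ mismatches in $P_i$. The footprints in each round then have total size $\tO(n^{1+\eps}+|S|)$.
\end{proof}

\section{Rigid Motions in Space}\label{sec:space}
In this section $P,Q\subseteq\R^3$, the pattern is not collinear, and $\eps=0.01$. We first decompose the pattern and compute candidates. We then give two ways of checking them.

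\subsection{Collinear Pieces and Candidates}

\begin{lemma}[Decomposition]\label{lem:decomposition}
In time $\tO(m^{3/2})$ we can compute a separated family of balls $B_1,\dots,B_L$ with centers $c_i$ and radii $\rho_i$, a partition of $P$ into \emph{pieces} $P_1,\dots,P_L$, and triples $T_1,\dots,T_L$, such that:
\begin{enumerate}
\item[(a)] $P_i$ is collinear and $c_i\in P_i\subseteq B_i$.
\item[(b)] $T_i=(c_i,c_i',c_i'')$ is a non-collinear triple in $P\cap B_i$ with $|c_i-c_i''|=\rho_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\in P$, let $p'$ be a nearest other point of $P$, let $\ell_p$ be the line through $p$ and $p'$, and let $p''$ be a point of $P\setminus\ell_p$ nearest to $p$. Consider the ball with center $p$ and radius $|p-p''|$. It contains the triple $(p,p',p'')$, and all points of $P$ in its interior lie on $\ell_p$. Apply Lemma~\ref{lem:separated}(c) to these balls, and assign each point of $P$ to a kept ball that has it in its interior. A kept center is interior only to its own ball, so (a) and (b) hold.

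For the running time, compute the $\lceil\sqrt m\rceil$ nearest neighbors of each $p$. If one of them is off $\ell_p$, then we can choose $p''$ among them. Otherwise $\ell_p$ contains more than $\sqrt m$ points of $P$. By Theorem~\ref{thm:incidence}(c) there are $O(\sqrt m)$ such lines. Along any one of them, the squared distances to the points off the line are linear functions plus a common quadratic term. Computing the lower envelope of these linear functions gives $p''$ for all relevant $p$ on the line in time $O(m\log m)$.

The points of $P$ interior to a kept ball are either among the listed neighbors of its center or consecutive on one of these lines. By Lemma~\ref{lem:separated}(a) their total number is $O(m)$. So the greedy scan also takes time $\tO(m^{3/2})$.
\end{proof}

From now on let $K=n/L$.

\begin{lemma}[Few Candidates and Few Quotients]\label{lem:candidates}
In time $\tO(n^{7/4+\eps})$ we can compute a set $S$ of motions that, with high probability, contains all occurrences and satisfies
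\[
|S|=O(nK^{2/3+\eps})\qquad\text{and}\qquad|\{gh^{-1}:g,h\in S\}|=O(nK^{11/3+\eps}).
\]
\end{lemma}
\begin{proof}
List the motions that map $T_1$ into $Q$, using Theorem~\ref{thm:incidence}(b). Keep those that also map $O(\log n)$ random triples $T_i$ into $Q$. With high probability, each remaining motion maps at least $0.9L$ of the triples into $Q$.

Apply Lemma~\ref{lem:windows} with $x=CK$ for a large constant $C$, so that every separated family has at most $0.1L$ heavy balls. Call $i$ \emph{good} for $g$ if $gT_i$ lies in $Q$ and $gB_i$ is light. Every $g\in S$ has at least $0.8L$ good indices. If $i$ is good for $g$, then $gT_i$ lies in a window of $\cW_{\rho_i}$. For any $\rho$ and any non-collinear triple, Theorem~\ref{thm:incidence}(b) bounds the number of congruent triples that lie in a window of $\cW_\rho$ by
\begin{equation}\label{eq:triples}
\sum_{W\in\cW_\rho}O(|W|^{5/3+\eps})=O(nK^{2/3+\eps}).
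\end{equation}
So each index is good for $O(nK^{2/3+\eps})$ motions. Double counting gives the bound on $|S|$.

For the quotients, call a non-collinear triple $(q,q',q'')$ in $Q$ \emph{local} if the ball with center $q$ and radius $|q-q''|$ is light and contains $q'$. For each $q$, the largest such ball has $O(K)$ points of $Q$. Hence there are $O(nK^2)$ local triples. Say that a motion \emph{respects} a local triple if it maps the triple into a window of $\cW_{|q-q''|}$. By \eqref{eq:triples}, each local triple is respected by $O(nK^{2/3+\eps})$ motions.

Let $g,h\in S$. At least $0.6L$ indices $i$ are good for both. The corresponding triples $hT_i$ are distinct and local, and $gh^{-1}$ respects all of them. So the number of distinct quotients is $O(nK^2\cdot nK^{2/3+\eps}/L)=O(nK^{11/3+\eps})$.
\end{proof}

\subsection{Many Pieces}

\begin{lemma}[Checking via Matrix Multiplication]\label{lem:many}
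If $K\le n^{0.1}$, then we can find all occurrences in $S$ in time $O(n^{1.95})$.
\end{lemma}
\begin{proof}
Let $t=\lceil(nK^{11/3+\eps})^{1/2}\rceil$. Then $t=O(n^{0.684})$ and $|S|=O(n^{1.07})$, and $S$ has $O(t^2)$ quotients. Filter $S$ so that each motion has at most $2n/t$ mismatches. This takes time $\tO(t|S|)$. If fewer than $t$ motions remain, check them directly. Otherwise pick distinct $h_1,\dots,h_t\in S$, and let $Z=\bigcup_ih_iP$. Then $|Z|\le3n$.

Compute the set of all quotients $gh_i^{-1}$ with $g\in S$ and $i\le t$. Keep each of its elements independently with probability $\Theta(\log n/t)$, and let $U$ be the resulting set. With high probability $|U|=\tO(t)$. For a fixed $g$, the $t$ quotients $gh_i^{-1}$ are distinct. So with high probability every $g\in S$ can be written as $g=uh_i$ with $u\in U$. We find these representations in time $\tO(t|S|)$.

Define two zero-one matrices. For $i\le t$ and $z\in Z$, let $M_1[i,z]=1$ if and only if $z\in h_iP$. For $z\in Z$ and $u\in U$, let $M_2[z,u]=1$ if and only if $u(z)\in Q$. Then
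\[
(M_1M_2)[i,u]=|uh_iP\cap Q|,
\]
so the product reveals all occurrences. It splits into $\tO(n/t)$ products of $t\times t$ matrices. The total time is $\tO(nt^{1.38}+t|S|)=O(n^{1.95})$.
\end{proof}

\subsection{Few Pieces}
A \emph{placement} of the piece $P_i$ is the restriction of some $g\in S$ to $P_i$. Many candidates can share a placement, and we check each placement only once.

\begin{lemma}[Checking via Placements]\label{lem:fewpieces}
If $|S|=O(N)$ with $n\le N\le n^2/L$, then we can find all occurrences in $S$ in time $\tO(n\sqrt{NL})$.
\end{lemma}
\begin{proof}
A motion is an occurrence if and only if none of its $L$ placements has a mismatch. We check the pieces with fewer than four points directly. For every other piece $P_i$ we proceed as follows.
\begin{enumerate}
\item List its distinct placements, each represented by the images of two points. Discard those that do not match $c_i$. Filter the others so that each matches at least half of $P_i$. Call the remaining placements \emph{plausible}.
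\item Filter the plausible placements so that each has at most $2\sqrt{|P_i|}$ mismatches.
\item Group the remaining placements by their image line and their direction along it. The placements in one group differ by translations.
\end{enumerate}
Finally, pick a random integer $\lambda$ from a polynomially large range, and map $\R^3$ to $\R$ by $(y_1,y_2,y_3)\mapsto y_1+\lambda y_2+\lambda^2y_3$. With high probability this map is injective on the union of $Q$ and the images of all placements. It turns each group into a set of translations of one set of reals. We check all groups of all pieces with a single call to Lemma~\ref{lem:fans}.

With high probability no placement without mismatches is discarded, so the algorithm is correct. The small pieces, Step~1 and the final lookups take time $\tO(NL)$, and $NL\le n\sqrt{NL}$. For the remaining cost, split the pieces into $O(\log n)$ classes by size, and apply the following claim to each class.

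\begin{claim}[Running Time]
Let $j\ge4$. For the pieces with $j\le|P_i|<2j$, the time spent in Steps~2 and~3 and the total footprint of their groups are $\tO(n\sqrt{NL})$.
\end{claim}
\begin{proof}
Let $L_j\le\min\{L,n/j\}$ be the number of these pieces. Apply Lemma~\ref{lem:windows} with $x=j\sqrt{N/L}\ge1$. Call the placement of $P_i$ by $g$ light or heavy according to the ball $gB_i$. Since $c_i\in P_i$, this ball depends only on the placement.

Each $g\in S$ has $O(n/x)$ heavy placements. Each of them adds $\tO(j)$ to the time and to the footprints. In total the heavy placements contribute $\tO(Nnj/x)=\tO(n\sqrt{NL})$.

Now fix a piece $P_i$. The images of the matched points of a light plausible placement lie in one window $W\in\cW_{\rho_i}$. They also lie on a line that contains at least $j/2$ points of $W$. By Theorem~\ref{thm:incidence}(c), the number of incidences between a window and such lines, summed over all windows, is
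\[
I=\sum_{W\in\cW_{\rho_i}}O\bigl(|W|^2/j^2+|W|\bigr)=O(nx/j^2+n).
\]
A placement is determined by its line, its direction, and the image of $c_i$. So $P_i$ has at most $2I$ light plausible placements. Each line carries at most two groups, so the matched points of these placements add at most $2I$ to the footprints. Each placement also costs $\tO(\sqrt j)$ time in Steps~2 and~3. If it survives Step~2, its mismatches add $O(\sqrt j)$ to the footprints.

Summing over the $L_j$ pieces, the light placements contribute
\[
\tO\bigl(L_j\sqrt j\,(nx/j^2+n)\bigr)=\tO\bigl(n\sqrt{NL}+nL_j\sqrt j\bigr).
\]
The claim follows since $L_j\sqrt j\le\sqrt{Ln}\le\sqrt{NL}$.
\end{proof}

\noindent A group has no more placements than its footprint has points. So the call to Lemma~\ref{lem:fans} also takes time $\tO(n\sqrt{NL})$.
\end{proof}

\subsection{Putting the Two Cases Together}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
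Apply Lemmas~\ref{lem:decomposition} and~\ref{lem:candidates}. If $K\le n^{0.1}$, use Lemma~\ref{lem:many}. Otherwise use Lemma~\ref{lem:fewpieces} with $N=nK^{2/3+\eps}$, which satisfies $n\le N\le nK=n^2/L$. This takes time
\[
\tO\bigl(n\sqrt{NL}\bigr)=\tO\bigl(n^2K^{-1/6+\eps/2}\bigr)=O(n^{1.99}).\qedhere
\]
\end{proof}

\paragraph{Collinear Patterns}
If $P\subseteq\R^3$ is collinear with $m\ge2$, we treat it as a single piece inside a single ball. Fix two points of $P$. Spherical range searching \cite{AM94} lists the $O(n^{5/3})$ pairs of $Q$ at their distance in time $O(n^{5/3+\eps})$. For each such ordered pair, put into $S$ one motion that maps the two points to it. Lemma~\ref{lem:fewpieces} does not use the triples $T_i$. With $L=1$ and $N=n^{5/3}$, it lists all congruent copies of $P$ in time $\tO(n^{11/6})$.

\end{document}
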